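\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bfH}{\mathbb{H}}
\newcommand{\bfR}{\mathbb{R}}
\newcommand{\bfS}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The asymptotic Plateau problem]
{The Asymptotic Plateau Problem for Elliptic Weingarten Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\label{sec1}

In this paper we determine the dimensions in which the asymptotic Plateau problem in hyperbolic space is solvable for general curvature functions and arbitrary boundaries. The data are a symmetric function $f$ of $n$ variables, a constant $\sigma$ and a set $\Gamma\subset\partial_\infty\bfH^{n+1}$. One looks for a complete hypersurface $\Sigma\subset\bfH^{n+1}$ with
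\be\label{eq1.1}
f(\kappa[\Sigma])=\sigma,
\ee
\be\label{eq1.2}
\partial_\infty\Sigma=\Gamma,
\ee
where $\kappa[\Sigma]$ is the vector of principal curvatures. We solve this problem in $\bfH^3$, by means of an existence theorem for embedded Weingarten surfaces in arbitrary three-manifolds. We also show that it can be unsolvable in $\bfH^{n+1}$ for every $n\geq3$.

Throughout, $\Omega\subset\partial_\infty\bfH^{n+1}$ is a nonempty open set with nonempty exterior $\Omega'$, and $\Gamma=\partial\Omega=\partial\Omega'$. No regularity or connectedness is assumed. We say that a properly embedded hypersurface $\Sigma$ \emph{spans} $\Omega$ if it bounds a closed region $G$ which contains a neighborhood in $\bfH^{n+1}$ of each point of $\Omega$ and misses a neighborhood of each point of $\Omega'$. This implies \eqref{eq1.2}. Curvatures are taken with respect to the outer normal $\nu$ of $G$, and are positive when $\Sigma$ bends towards $\nu$. In the half-space model, a vertical graph over $\Omega$ with zero boundary values and upward normal spans $\Omega$.

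Guan and Spruck \cite{GS} posed the problem for $\sigma\in(0,1)$ and smooth symmetric functions $f$, defined in an open symmetric convex cone $K$ containing the positive cone $K_n^+$, such that
\be\label{eq1.3}
f_i>0 \mbox{ in $K$},\quad \mbox{$f$ is concave},\quad f>0\mbox{ in $K$},\quad f=0\mbox{ on $\partial K$},
\ee
\be\label{eq1.4}
\mbox{$f$ is homogeneous of degree one},\quad f(1,\dots,1)=1.
\ee
(Their further assumption on $f(\lambda_1,\dots,\lambda_n+R)$ follows from $f_n>0$.) They found a vertical graph solving \eqref{eq1.1}--\eqref{eq1.2} when $\Omega\subset\bfR^n$ is bounded, smooth and mean convex and $\sigma>\sigma_0\approx0.37$. Xiao \cite{Xi} lowered $\sigma_0$. For the higher order mean curvatures the restriction on $\sigma$ was removed by Lu \cite{Lu}, Wang \cite{Wa} and Mei and Yan \cite{MY}, again for graphs over mean convex domains; see also \cite{SS}.

Solutions with general boundary are known in two main situations. For the mean curvature they are obtained by minimization (Anderson \cite{An}, Tonegawa \cite{To}). For $K=K_n^+$ they are locally convex graphs (Labourie \cite{La}, Rosenberg and Spruck \cite{RS}, Guan, Spruck and Xiao \cite{GSX}). For other $f$ one cannot expect a graph, and in general there is no functional to minimize.

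When $n=2$ we shall need neither concavity nor homogeneity. We consider smooth symmetric functions $f$ on $\bfR^2$ which are uniformly elliptic,
\be\label{eq1.5}
\lambda\leq f_i\leq\lambda^{-1}\;\;\mbox{in $\bfR^2$},\quad i=1,2,
\ee
and whose level curves have an asymptotic slope:
\be\label{eq1.6}
\kappa_2/\kappa_1\to-a\;\;\mbox{as $\kappa_1\to+\infty$ along a level curve of $f$}.
\ee
By \eqref{eq1.5}, $a\in(0,\infty)$ is the same for all level curves. Condition \eqref{eq1.6} is automatic if a level curve is convex, concave or semialgebraic. The class includes the linear relations $\kappa_1+\kappa_2=2\sigma$ as well as all the nonconvex cases of \cite{GS}.

\begin{lemma}\label{lem1.1}
Let $n=2$ and $\sigma>0$. If $f$ satisfies \eqref{eq1.3}--\eqref{eq1.4} with $K\neq K_2^+$, then $\{f=\sigma\}=\{\tilde f=\sigma\}$ for a smooth symmetric $\tilde f$ satisfying \eqref{eq1.5}--\eqref{eq1.6}.
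\end{lemma}

\begin{proof}
We have $K=\{\kappa_{\min}+a\kappa_{\max}>0\}$ with $0<a\leq1$. For $t\geq\sigma$ the equation $f(t,g(t))=\sigma$ defines a convex function $g$ with $g'(\sigma)=-1$. Since $f(1,g(t)/t)\to0$, we have $g(t)/t\to-a$, and hence $-1\leq g'\leq-a$. By symmetry the whole level curve is the graph of a smooth involution $g$ of $\bfR$ with $-1/a\leq g'\leq-a$. Take $\tilde f=\sigma+\sum(\kappa_i-g(\kappa_i))$.
\end{proof}

Our main result is the following.

\begin{theorem}\label{th1.2}
Let $n=2$. Suppose $f$ satisfies \eqref{eq1.5}--\eqref{eq1.6} and $f(\sigma,\sigma)=\sigma$, where $-1<\sigma<1$. Then every $\Omega$ is spanned by a smooth, complete, properly embedded surface $\Sigma\subset\bfH^3$ satisfying \eqref{eq1.1}--\eqref{eq1.2} and
\be\label{eq1.7}
|\kappa[\Sigma]|\leq C\;\;\mbox{on $\Sigma$},
\ee
where $C$ depends only on $f$ and $\sigma$. If $\Omega\subset\bfR^2$ is a bounded $C^2$ domain in the half-space model, then the vertical component $\nu^3$ of the Euclidean unit normal tends to $\sigma$ at $\Gamma$.
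\end{theorem}

In particular $\Gamma$ may be any Jordan curve. For $K=K_n^+$, bounded smooth $\Omega$ and $\sigma\in(0,1)$, a vertical graph solving \eqref{eq1.1}--\eqref{eq1.2} is given by \cite[Theorem 1.3]{GSX}. Together with Lemma~\ref{lem1.1} this settles the problem of \cite{GS} in $\bfH^3$.

\begin{corollary}\label{cor1.3}
Let $n=2$. For every $f$ satisfying \eqref{eq1.3}--\eqref{eq1.4} and every $\sigma\in(0,1)$, every bounded smooth domain $\Omega\subset\bfR^2$ is spanned by a smooth solution of \eqref{eq1.1}--\eqref{eq1.2} with $\kappa[\Sigma]\in K$.
\end{corollary}

This is false in every higher dimension.

\begin{theorem}\label{th1.4}
Let $n\geq3$. There is a function $f$ satisfying \eqref{eq1.3}--\eqref{eq1.4}, with all $f_i$ between two positive constants, for which the following holds. For every sufficiently small $\sigma>0$ there is a bounded domain $\Omega\subset\bfR^n$, with real analytic boundary diffeomorphic to $\bfS^{n-2}\times\bfS^1$, which is not spanned by any $C^2$ solution of \eqref{eq1.1}.
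\end{theorem}

Theorem~\ref{th1.2} comes from a general principle: in dimension three, barriers alone produce smooth embedded solutions. If $\varphi$ is a $C^2$ function on a Riemannian manifold and $D\varphi\neq0$, let $\kappa[\varphi]$ denote the principal curvatures of its level sets with respect to $\nu=D\varphi/|D\varphi|$. These are the eigenvalues of $-D^2\varphi/|D\varphi|$ on $\nu^\perp$. Let $b$ be smooth and without critical points in $\{b<0\}$. We call $\{b<0\}$ a \emph{lower barrier} for the equation $f(\kappa)=\psi$ if $f(\kappa[b])>\psi$ there, and an \emph{upper barrier} if $f(\kappa[-b])<\psi$ there.

\begin{theorem}\label{th1.5}
Let $N$ be a Riemannian three-manifold without boundary, not necessarily complete. Let $\psi\in C^\infty(N)$ be bounded and let $f$ satisfy \eqref{eq1.5}--\eqref{eq1.6}. Suppose $D^-$ is a union of lower barriers, $D^+$ is a union of upper barriers, and $D^-\cap D^+=\emptyset$. Then there is a closed region $G$ with
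\[ D^-\subset G\subset N\setminus D^+ \]
whose boundary $\Sigma$ is a smooth properly embedded surface satisfying $f(\kappa[\Sigma])=\psi$. On each compact set $|\kappa[\Sigma]|$ is bounded in terms of $f$, $\sup|\psi|$, and local bounds for $D\psi$ and the metric.
\end{theorem}

\begin{corollary}\label{cor1.6}
Let $B$ be a compact connected Riemannian three-manifold with boundary, $\psi\in C^\infty(B)$, and let $f$ satisfy \eqref{eq1.5}--\eqref{eq1.6}. Let $U^\pm\subset\partial B$ be disjoint nonempty open sets. Suppose $f(\kappa[\partial B])>\psi$ on $U^-$ for the inner normal, and $f(\kappa[\partial B])<\psi$ on $U^+$ for the outer normal.

(i) If $U^-\cup U^+=\partial B$, then a smooth closed embedded surface with $f(\kappa)=\psi$ separates $U^-$ from $U^+$.

(ii) If $\Gamma=\partial B\setminus(U^-\cup U^+)$ is the common boundary of $U^\pm$, then there is a smooth properly embedded surface $\Sigma\subset\intr B$ with $f(\kappa)=\psi$ and $\ol\Sigma\cap\partial B=\Gamma$.
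\end{corollary}

For example, when $f(0,0)=0$, every Jordan curve on a smooth uniformly convex surface in $\bfR^3$ bounds an embedded surface with $f(\kappa)=0$. Earlier existence results for general Weingarten relations in $\bfR^3$ concern graphs \cite{BGLZ,Be}; for a constant ratio of principal curvatures see \cite{SkY}. We do not control the topology of $\Sigma$, and we do not know whether \eqref{eq1.6} can be omitted.

To prove Theorem~\ref{th1.5} we extend $f$ to a function $F$ of three variables and solve $F(\kappa)=\psi+\e u$ for graphs in $N\times\bfR$. The cylinder $\Sigma\times\bfR$ arises as a limit of these graphs. This regularization comes from the work of Schoen and Yau \cite{SY} on Jang's equation; it was used to construct marginally trapped surfaces by Andersson and Metzger \cite{AM} and Eichmair \cite{Ei}. In those papers the leading term is the mean curvature, and compactness comes from the theory of minimal hypersurfaces.

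Here we use the freedom in the choice of $F$. We arrange that at large curvature the equation approaches
\be\label{eq1.8}
H=c|A|,\qquad c=\frac{1-a}{\sqrt{1+a^2}}\in(-1,1),
\ee
where $H=\sum\kappa_i$ and $|A|^2=\sum\kappa_i^2$. The main step is a Bernstein theorem for stable solutions of \eqref{eq1.8} in $\bfR^4$. The linearized operator is not self-adjoint. Nevertheless a refined Kato inequality gives an estimate of Schoen--Simon--Yau type \cite{SSY} for $\int|A|^q$ with some $q>3$, for the whole range of $c$, and this is just what cubic volume growth requires.

In Section~\ref{sec2} we construct $F$ and collect facts about viscosity solutions. In Sections~\ref{sec3} and \ref{sec4} we reduce the existence theorems to an interior estimate for graphs which is independent of the gradient. The Bernstein theorem is proved in Section~\ref{sec5} and the interior estimate in Section~\ref{sec6}. Theorem~\ref{th1.4} is proved in Section~\ref{sec7}.

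\section{Viscosity solutions and the extended operator}
\label{sec2}

Put $P(\xi)=\sum(\lambda^{-1}\xi_i^+-\lambda\xi_i^-)$; this function is subadditive. We call a symmetric function $F$ \emph{$\lambda$-elliptic} if
\be\label{eq2.1}
F(\kappa)-F(\kappa')\leq P(\kappa-\kappa')\;\;\mbox{for all $\kappa,\kappa'$}.
\ee
Equivalently, $F$ is Lipschitz and $\lambda\leq F_i\leq\lambda^{-1}$ almost everywhere. It is then uniformly elliptic as a function of symmetric matrices. With $c$ as in \eqref{eq1.8}, set
\[ F_c(\kappa)=\kappa_1+\kappa_2+\kappa_3-c|\kappa|,\qquad\kappa\in\bfR^3. \]
Decreasing $\lambda$ in \eqref{eq1.5}, we assume $\lambda\leq(1-|c|)/2$.

\begin{lemma}\label{lem2.1}
Suppose $f$ satisfies \eqref{eq1.5}--\eqref{eq1.6}. Given $m>0$ and $0<\delta\leq\lambda$, there are a $\lambda$-elliptic function $F$ on $\bfR^3$ and a constant $C_0$ such that
\be\label{eq2.2}
|F(\kappa)-F_c(\kappa)|\leq\delta|\kappa|+C_0,
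\ee
and $F(\kappa_1,\kappa_2,0)-t$ has the sign of $f(\kappa_1,\kappa_2)-t$ whenever $|t|\leq m$.
\end{lemma}

\begin{proof}
Let $Z\subset\bfR^3$ be the union of the coordinate planes. Regard $f$ as a function on $Z$ by deleting a zero entry. Then $f$ satisfies \eqref{eq2.1} on $Z$, since for points in different planes
\[ f(s,t)-f(s',t')\leq P(s-s',t-t')\leq P(s-s',t,-t'). \]
Hence $\hat f(\kappa)=\inf_{\mu\in Z}\{f(\mu)+P(\kappa-\mu)\}$ is a symmetric $\lambda$-elliptic extension of $f$.

In each coordinate plane the set $\{|f|\leq m\}$ lies within bounded distance of a level curve. So $F_c=o(|\kappa|)$ on this set, by \eqref{eq1.6}. Choose $C_0$ so that $|f-F_c|\leq R:=\delta|\kappa|+C_0$ there. The functions $F_c\pm R$ are $\lambda$-elliptic, and therefore so is
\[ F=\max\{F_c-R,\,\min\{\hat f,\,F_c+R\}\}. \]
It satisfies \eqref{eq2.2} and equals $f$ on $Z\cap\{|f|\leq m\}$. The last assertion follows by monotonicity.
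\end{proof}

Since $F$ is not concave we work with viscosity solutions (see \cite{CIL}, and \cite{Tr} for curvature equations), in their usual formulation for sets. Let $\Psi$ be a continuous function on a Riemannian manifold, and consider $C^2$ test functions $\varphi$ with $D\varphi\neq0$. A closed set $G$ is a \emph{subsolution} of $F(\kappa)=\Psi$ if $F(\kappa[\varphi])\geq\Psi$ at every local maximum of $\varphi|_G$. It is a \emph{supersolution} if $F(\kappa[\varphi])\leq\Psi$ at every local minimum of $\varphi|_G$.

We write $G^*$ for the closure of the complement of $G$, and call $G$ a \emph{solution} if $G$ is a subsolution and $G^*$ is a supersolution. For a $C^2$ region this means that $F(\kappa[\partial G])=\Psi$ for the outer normal. A continuous function $u$ is a solution if its subgraph $\{z\leq u(x)\}$ is. The property of being a solution passes to local $C^1$ limits of regions.

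The next lemma is a standard improvement of flatness, as in \cite[Chapter 8]{CC} and \cite{Sa}.

\begin{lemma}\label{lem2.2}
Given $\lambda$ and $L$ there are $\vartheta_0,\alpha\in(0,\frac12)$ and $C$ with the following property. Let $0<\vartheta\leq\vartheta_0$, let $F$ be $\lambda$-elliptic, and let $v$ be an $L$-Lipschitz solution of $F(\kappa)=\Psi$ over $B_1\subset\bfR^3$. Suppose that along the graph the ambient metric $\bar g$ and $\Psi$ satisfy
\[ |\bar g-I|\leq\tfrac12,\qquad|\partial\bar g|+|\Psi-F(0)|\leq\vartheta^2, \]
and that $|v-l|\leq\vartheta$ for an affine function $l$. Then $\|v-l\|_{C^{1,\alpha}(B_{1/2})}\leq C$.
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\vartheta_j\to0$, and let $w_j=(v_j-l_j)/\vartheta_j$. If a quadratic polynomial $q$ touches $w_j$, then $l_j+\vartheta_jq$ has gradient at most $L$ at the contact point. The principal curvatures of its graph there are the eigenvalues of
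\[ \gamma\big(\vartheta_jD^2q+O(\vartheta_j^2)\big)\gamma, \]
where $\gamma$ is a positive definite matrix depending continuously on this gradient and on $\bar g_j$. So $w_j$ satisfies Pucci's extremal inequalities with right hand sides $O(\vartheta_j)$. By the Krylov--Safonov estimate a subsequence converges locally uniformly to some $w$.

The functions $\vartheta_j^{-1}(F_j(\vartheta_j\,\cdot)-F_j(0))$ subconverge to a $\lambda$-elliptic $F_*$ with $F_*(0)=0$. Thus $w$ solves $F_*(\gamma D^2w\,\gamma)=0$ with a constant matrix $\gamma$. By \cite[Corollary 5.7]{CC}, $w$ has a universal interior $C^{1,2\alpha}$ bound for some $\alpha<\frac12$.

It follows that for some fixed $\rho\in(0,1)$ and all small $\vartheta$, $v$ is within $\vartheta\rho^{1+\alpha}$ of an affine function on $B_\rho$. Then $v(\rho x)/\rho$ satisfies the hypotheses with $\vartheta\rho^\alpha$ in place of $\vartheta$ and $\rho F(\cdot/\rho)$ in place of $F$. Iterating at each point of $B_{1/2}$ proves the lemma.
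\end{proof}

\begin{lemma}\label{lem2.3}
Let $G$ be a solution with $C^{1,\alpha}$ boundary, where $F$ is $\lambda$-elliptic and $\Psi$ and the metric are smooth. Suppose that $F$ is concave, or that $F$ is smooth and $\dim\partial G=2$. Then $\partial G$ is $C^{2,\alpha'}$ for some $\alpha'>0$, with local estimates. It is smooth wherever $F$ is smooth near $\kappa[\partial G]$.
\end{lemma}

\begin{proof}
Write $\partial G$ locally as a graph and regard the gradient as a given H\"older continuous coefficient. The equations with frozen coefficients have interior $C^{2,\bar\alpha}$ estimates, by the Evans--Krylov theorem in the first case and by Nirenberg's theorem \cite{Ni} in the second. Now apply Caffarelli's perturbation theorem \cite[Theorem 8.1]{CC} and then Schauder theory.
\end{proof}

\section{The approximating problems and the continuity method}\label{sec3}

We first state the interior estimate. Let $M\subset\bfR^4$ be an embedded $C^1$ hypersurface and $X\in M$. Let $\vartheta_0$ be the constant of Lemma~\ref{lem2.2} for $L=1$. Using the Euclidean metric, we define the \emph{graph radius} $r(X)$ as the supremum of those $r$ for which the whole intersection
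\[ M\cap\{X+\xi+t\nu(X):\ \xi\in T_XM,\ |\xi|<r,\ |t|<r\} \]
is a graph $t=v(\xi)$ over $\{|\xi|<r\}$ with $|Dv|\leq\vartheta_0$. A lower bound for $r$ thus also keeps different sheets of $M$ apart.

\begin{theorem}\label{th3.1}
Given $c\in(-1,1)$ and $\lambda$ there is $\delta\in(0,\lambda]$ such that for each $C_0$ the following holds with some $r_0=r_0(c,\lambda,C_0)>0$. Let $F$ be $\lambda$-elliptic and satisfy \eqref{eq2.2}. Let $g$ be a metric on $B_2\subset\bfR^3$ with $|g-I|\leq\frac12$ and $|\partial g|\leq C_0$. Let $u\in C^1(B_2)$ solve $F(\kappa)=\Psi$ in the metric $g+dz^2$, with $|\Psi|\leq C_0$ on its graph $M$. Then $r(X)\geq r_0$ at all points of $M$ over $B_{1/2}$.
\end{theorem}

Note that $\delta$ does not depend on $C_0$. The proof is given in Section~\ref{sec6}.

By Lemma~\ref{lem2.2}, a lower bound for the graph radius gives a $C^{1,\alpha}$ bound for the local graphs $v$ on smaller discs. So any sequence of solutions with locally uniform bounds for $\Psi$ and $1/r$ has a subsequence converging locally in $C^1$, with multiplicity one, to a region with properly embedded $C^{1,\alpha}$ boundary. The boundary may be empty. The limit inherits the same local graph representation. We use this compactness repeatedly.

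Now let $N$ be a closed Riemannian three-manifold and $\psi\in C^\infty(N)$, and let $F$ be as in Theorem~\ref{th3.1}. For $\e\in(0,1)$ consider the equation
\be\label{eq3.1}
F(\kappa)=\psi(x)+\e z\;\;\mbox{in $N\times\bfR$}.
\ee
We write $G+\tau$ for the vertical translate of a set $G$.

\begin{proposition}\label{prop3.2}
Equation \eqref{eq3.1} has a solution $u=u_\psi$ whose Lipschitz constant depends only on $\e$, $\lambda$, $N$ and $\sup|D\psi|$. Moreover $|u_\psi-u_{\psi'}|\leq\e^{-1}\sup|\psi-\psi'|$, and $u_0$ is constant.
\end{proposition}

\begin{proof}
We use Perron's method. The set $\{\e z\leq F(0)-\max\psi\}$ is a subsolution. Testing with $z$ shows that any subsolution which is bounded above lies in $\{\e z\leq F(0)-\min\psi\}$. Let $G$ be the closure of the union of all such subsolutions. It is a subsolution, because a strict local maximum on $G$ is a limit of local maxima on members of the union. Downward translates of subsolutions are subsolutions, so $G$ is the subgraph of a bounded function $u$. The last two assertions follow from this definition.

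Suppose $G^*$ is not a supersolution. Then some $\varphi|_{G^*}$ has a strict local minimum $0$ at a point $X$ where $F(\kappa[\varphi])>\psi+\e z$. Take a small closed ball $B$ about $X$ and $t>0$ with $\varphi>t$ on $G^*\cap\partial B$. Then $G\cup(B\cap\{\varphi\leq t\})$ is a subsolution containing a neighborhood of $X$. This contradicts $X\in G^*$.

Let $d(\tau)=\dist(G,G^*+\tau)$. This function is continuous, and positive for large $\tau$. Fix $d_0>0$ less than the injectivity radius, and suppose that $d=d(\tau)\in(0,d_0)$ is attained at $X\in G$, $Y\in G^*+\tau$. Let $\nu$ be the direction of the geodesic from $X$ to $Y$, and identify its normal spaces by parallel transport.

Apply the theorem on sums \cite[Theorem 3.2]{CIL}, in normal coordinates at $X$ and $Y$, to the zero functions on the two sets, with the distance as test function. We obtain symmetric forms $A_X,A_Y$ on $\nu^\perp$ with
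\[ F(A_X)\geq(\psi+\e z)(X),\quad F(A_Y)\leq(\psi+\e z)(Y)-\e\tau,\quad A_X-A_Y\leq Cd\,I. \]
The last inequality comes from the second variation of length along parallel normal fields. Hence $\e\tau\leq C'd(\tau)$. By continuity, $d(\tau)\geq\min\{d_0,\e\tau/C'\}$ for all $\tau>0$. This says that $u(x)\leq u(y)+\tau$ whenever $\dist(x,y)<\min\{d_0,\e\tau/C'\}$, so $u$ is Lipschitz.
\end{proof}

The height estimate is local.

\begin{lemma}\label{lem3.3}
If $r$ is less than the injectivity radius at $x$, then
\be\label{eq3.2}
-C_r-\sup_{B_r(x)}\psi\leq\e u(x)\leq C_r-\inf_{B_r(x)}\psi,
\ee
where $C_r$ depends only on $F$, $r$ and the metric on $\ol B_r(x)$.
\end{lemma}

\begin{proof}
The graph of $\mu=\log(1-\dist(\cdot,x)^2/r^2)$ has bounded principal curvatures. At a minimum point $y\in B_r(x)$ of $u-\mu$ we therefore have $-C_r\leq\psi(y)+\e u(y)$. Also $u(x)\geq u(y)-\mu(y)\geq u(y)$. For the upper bound consider a maximum of $u+\mu$.
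\end{proof}

\begin{proposition}\label{prop3.4}
The solution $u_\psi$ is of class $C^1$.
\end{proposition}

\begin{proof}
The functions $u^t=u_{t\psi}$, $0\leq t\leq1$, have a common Lipschitz constant and depend continuously on $t$ in $C^0$. Let $T$ be the set of $t$ for which $u^t\in C^1(N)$. Then $0\in T$.

Let $t\in T$. On all balls of one sufficiently small radius, $u^t$ satisfies the rescaled hypotheses of Lemma~\ref{lem2.2} with room to spare. So does $u^{t'}$ for $t'$ near $t$. Thus $T$ is open. By Theorem~\ref{th3.1} and the Lipschitz bound, the gradients $Du^t$, $t\in T$, are equicontinuous. Thus $T$ is closed.
\end{proof}

\begin{corollary}\label{cor3.5}
There is a solution $G\subset N$ of $F(\kappa_1,\kappa_2,0)=\psi$ with embedded $C^{1,\alpha}$ boundary. Its graph radius near any point is bounded below in terms of $F$ and of local bounds for $\psi$ and the metric. Moreover,
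\be\label{eq3.3}
x\in G\;\mbox{ if }\sup_{B_r(x)}\psi<-C_r,\qquad
x\notin G\;\mbox{ if }\inf_{B_r(x)}\psi>C_r.
\ee
\end{corollary}

\begin{proof}
By \eqref{eq3.2} and Proposition~\ref{prop3.4}, Theorem~\ref{th3.1} applies to the solutions of \eqref{eq3.1} with local constants independent of $\e$. As $\e\to0$ their subgraphs subconverge to a solution $G_0\subset N\times\bfR$ of $F(\kappa)=\psi$ with $G_0-\tau\subset G_0$ for $\tau>0$. As $\tau\to\infty$ the solutions $G_0-\tau$ converge locally in $C^1$ to their intersection, which has the form $G\times\bfR$. Using test functions independent of $z$ we get the equation for $G$. Finally, under the hypotheses in \eqref{eq3.3}, \eqref{eq3.2} shows that $u\to+\infty$, respectively $u\to-\infty$, uniformly near $x$.
\end{proof}

\section{Barriers and the asymptotic angle condition}
\label{sec4}

\begin{proof}[Proof of Theorem~\ref{th1.5}]
Take $\delta$ from Theorem~\ref{th3.1}, and then $F$ from Lemma~\ref{lem2.1} with $m=1+\sup|\psi|$. We may assume that $N$ is connected. If $N$ is closed, all barriers are empty and we use Corollary~\ref{cor3.5} directly. Otherwise write $D^\pm$ as countable unions of barriers $\{b_i^\pm<0\}$, and exhaust $N$ by compact smooth domains $N_j\subset\intr N_{j+1}$. The sets
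\[ K_j^\pm=N_j\cap\bigcup_{i\leq j}\{b_i^\pm\leq-1/j\} \]
are compact and disjoint.

Embed a neighborhood of $N_j$ isometrically in a closed three-manifold. On this manifold choose a smooth $\psi_j$ with
\[ \psi_j=\psi\mbox{ on $N_{j-1}$},\qquad\psi_j\leq\psi\mbox{ on $K_j^-$},\qquad\psi_j\geq\psi\mbox{ on $K_j^+$}. \]
Let $G_j$ be the corresponding region from Corollary~\ref{cor3.5}. We take $\pm\psi_j$ so large on a fixed neighborhood of $K_j^\pm\cap\partial N_j$ that, by \eqref{eq3.3}, $G_j^*$ misses $K_j^-\cap\partial N_j$ and $G_j$ misses $K_j^+\cap\partial N_j$.

Suppose $G_j^*$ meets $K_j^-$. Then for some $i\leq j$ the minimum of $b_i^-$ over $G_j^*\cap N_j$ is attained in $K_j^-$, hence in $\intr N_j$. There $F(\kappa[b_i^-],0)\leq\psi_j\leq\psi$, contrary to $f(\kappa[b_i^-])>\psi$. So $K_j^-\subset G_j$. Maximizing $-b_i^+$ over $G_j\cap N_j$ shows in the same way that $G_j\cap K_j^+=\emptyset$.

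On a fixed compact set $\psi_j=\psi$ for large $j$, so the graph radii of $\partial G_j$ are bounded below there. A subsequence converges to a region $G$ with $D^-\subset G\subset N\setminus D^+$. By Lemma~\ref{lem2.1} it solves $f(\kappa)=\psi$. Lemma~\ref{lem2.3} gives smoothness and the curvature bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1.6}]
Let $N=\intr B$. Let $d>0$ be smooth on $N$ and equal to the distance from $\partial B$ in a collar. For $p\in U^\pm$ take a cutoff function $\xi$ with $\xi(p)=1$, supported in the part of the collar over $U^\pm$. For small $t>0$ the set $\{d-t\xi<0\}$ is a lower barrier if $p\in U^-$ and an upper barrier if $p\in U^+$. Apply Theorem~\ref{th1.5} to the unions of these sets. The resulting $\Sigma$ separates $U^-$ from $U^+$ and does not accumulate on them. In case (ii) every neighborhood of a point of $\Gamma$ meets both $D^-$ and $D^+$, so $\Sigma$ accumulates at that point.
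\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1.2}]
Write $\sigma=\tanh\tau$. For an open round disc $\Delta\subset\partial_\infty\bfH^3$ let $d_\Delta$ be the signed distance from the plane bounded by $\partial\Delta$, negative on the side of $\Delta$. Both entries of $\kappa[d_\Delta]$ equal $-\tanh d_\Delta$. Hence
\[ D^-=\bigcup_{\Delta\subset\Omega}\{d_\Delta+\tau<0\},\qquad
D^+=\bigcup_{\Delta'\subset\Omega'}\{d_{\Delta'}-\tau<0\} \]
are unions of lower and upper barriers for \eqref{eq1.1}. They are disjoint, because $d_\Delta+d_{\Delta'}\geq0$ for disjoint discs. They contain neighborhoods of the points of $\Omega$ and of $\Omega'$ respectively. So the surface given by Theorem~\ref{th1.5} spans $\Omega$. It is complete since it is proper, and \eqref{eq1.7} holds since $\bfH^3$ is homogeneous.

Suppose $\Omega\subset\bfR^2$ is bounded and $C^2$, and let $X_j\in\Sigma$ tend to $\Gamma$. Let $h_j$ be the height of $X_j$ and $x_j$ the nearest point of $\Gamma$. There are discs of a fixed radius in $\Omega$ and in $\Omega'$ tangent to $\Gamma$ at $x_j$. The corresponding barriers are bounded by Euclidean spheres which are tangent to each other at $x_j$ and transverse to $\bfR^2$. Since $X_j$ lies between them, $|X_j-x_j|\leq Ch_j$.

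Apply the isometries $X\mapsto(X-x_j)/h_j$. Along a subsequence the two barriers converge to the two sides of a Euclidean half-plane with $\nu^3=\sigma$. By compactness the images of $\Sigma$ converge to this half-plane locally in $C^1$. Therefore $\nu^3(X_j)\to\sigma$.
\end{proof}

\section{Integral estimates for stable hypersurfaces}
\label{sec5}

In this section $0\leq c<1$, and $M\subset\bfR^4$ is a properly embedded $C^{2,\alpha}$ hypersurface satisfying \eqref{eq1.8}. Let $h_{ij}$ be its second fundamental form and $\ell=|A|$. The open set $M^+=\{\ell>0\}$ is smooth. There the linearization of $F_c$ under normal variations is
\[ \mathcal L=a^{ij}\nabla_{ij}+Q,\qquad a^{ij}=g^{ij}-\frac{c}{\ell}h^{ij},\qquad Q=\sum a_i\kappa_i^2, \]
where $a_i=1-c\kappa_i/\ell\in[1-c,1+c]$ are the eigenvalues of $a^{ij}$. We call $M$ \emph{stable} if in the interior of each compact smooth domain in $M^+$ there is a function $\phi>0$ with $\mathcal L\phi\leq0$.

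\begin{theorem}\label{th5.1}
If $M$ is stable and $|M\cap B_R|\leq CR^3$ for all $R\geq1$, then $M$ is a union of hyperplanes.
\end{theorem}

For $c=0$ this is contained in \cite{SSY}. The limiting case $c=1$ is that of zero scalar curvature, which is variational; for related results there see \cite{ACE}.

We work at points of $M^+$ in a principal frame, and write $\gamma=1-c^2$. Note that
\be\label{eq5.1}
2a_i-\gamma=1-2c\,\frac{\kappa_i}{\ell}+c^2\geq(1-c)^2.
\ee

\begin{lemma}\label{lem5.2}
On $M^+$,
\[ |\nabla A|^2-|\nabla\ell|^2\geq\frac23\sum(2a_i-\gamma)\ell_i^2. \]
\end{lemma}

\begin{proof}
By the Codazzi equations,
\[ |\nabla A|^2\geq\sum_i\Big(h_{iii}^2+3\sum_{j\neq i}h_{jji}^2\Big). \]
Fix $i$ and put $x_j=h_{jji}$. By \eqref{eq1.8} the vectors
\[ u=\frac{(\kappa_1,\kappa_2,\kappa_3)}{\ell},\qquad v=\frac{(a_1,a_2,a_3)}{\sqrt{3-c^2}} \]
are orthonormal. Complete them to an orthonormal basis $u,v,w$ of $\bfR^3$, so that $u_i^2+v_i^2+w_i^2=1$. We have $x\cdot u=\ell_i$, and differentiating \eqref{eq1.8} gives $x\cdot v=0$. So $x=\ell_iu+tw$ for some $t$. Since $3-2w_i^2\geq3u_i^2$,
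\[
\begin{aligned}
3|x|^2-2x_i^2-\ell_i^2
&=2(v_i^2+w_i^2)\ell_i^2-4u_iw_i\ell_it+(3-2w_i^2)t^2\\
&\geq\frac23(3v_i^2+w_i^2)\ell_i^2+\frac13(2w_i\ell_i-3u_it)^2.
\end{aligned}
\]
Finally,
\[ 2a_i-\gamma=a_i^2+c^2(1-u_i^2)=3v_i^2+c^2w_i^2\leq3v_i^2+w_i^2. \]
Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th5.1}]
Contract Simons' identity
\[ \Delta h_{ij}=\nabla_{ij}H+Hh_{ik}h_{kj}-\ell^2h_{ij} \]
with $h^{ij}$ and substitute $H=c\ell$. The result is $\ell\,\mathcal L\ell=|\nabla A|^2-|\nabla\ell|^2$. By Lemma~\ref{lem5.2}, $s=\log\ell$ satisfies
\be\label{eq5.2}
a^{ij}s_{ij}\geq-Q+\frac13\sum(a_i-2\gamma)s_i^2.
\ee
If $\phi>0$ and $\mathcal L\phi\leq0$, then $w=\log\phi$ satisfies
\be\label{eq5.3}
-a^{ij}w_{ij}\geq Q+\sum a_iw_i^2.
\ee
The Codazzi equations give $\nabla_j(\ell a^{ij})=\ell_i-cH_i=\gamma\ell_i$. Hence for any $p$,
\be\label{eq5.4}
\nabla_j(\ell^pa^{ij})=\ell^p\big(\gamma+(p-1)a_i\big)s_i.
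\ee

For $0<\tau\leq1$ consider the vector field $Y^j=\ell^pa^{ij}(\tau s_i-w_i)$. By \eqref{eq5.2}--\eqref{eq5.4},
\[ \ell^{-p}\dv Y\geq(1-\tau)Q+\sum q_i, \]
where
\[ q_i=a_iw_i^2+\big(\gamma+(p-1)a_i\big)s_i(\tau s_i-w_i)+\frac\tau3(a_i-2\gamma)s_i^2. \]
When $p=\tau=1$ this is the quadratic form
\[ q_i=a_iw_i^2-\gamma s_iw_i+\frac13(a_i+\gamma)s_i^2. \]
It is uniformly positive definite, because by \eqref{eq5.1}
\[ 4a_i(a_i+\gamma)-3\gamma^2=(2a_i-\gamma)(2a_i+3\gamma)\geq2(1-c)^3. \]
Also $Q\geq(1-c)\ell^2$. We can therefore fix $p>1$, $\tau<1$ and $c_1>0$, depending only on $c$, such that
\[ \dv Y\geq c_1\ell^p\big(\ell^2+|\nabla s|^2+|\nabla w|^2\big). \]
Let $\zeta$ be Lipschitz with compact support in $M^+$. By stability, $\phi$ exists near this support. Multiplying by $\zeta^2$, integrating by parts and using the Cauchy--Schwarz inequality, we get
\be\label{eq5.5}
\int\ell^{p+2}\zeta^2\leq C\int\ell^p|\nabla\zeta|^2.
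\ee

We next extend \eqref{eq5.5} to $\zeta$ with compact support in $M$. Let $\chi_\mu=\min\{1,(\ell/\mu-1)^+\}$. By \eqref{eq5.2} and \eqref{eq5.4},
\[ \nabla_j(a^{ij}\ell_i)\geq-\ell Q+\frac\gamma3\,\ell|\nabla s|^2. \]
Multiply this by $\zeta^2\chi_\mu$ and integrate. Since $a^{ij}\ell_i\nabla_j\chi_\mu\geq0$, we find
\[ \int\ell|\nabla s|^2\zeta^2\chi_\mu\leq C\int\big(\ell^3\zeta^2+\ell|\nabla\zeta|^2\big). \]
Thus $\ell|\nabla s|^2\zeta^2$ is integrable on $M^+$, and
\[ \int\ell^p\zeta^2|\nabla\chi_\mu|^2\leq4\int_{\{\mu<\ell<2\mu\}}\ell^p|\nabla s|^2\zeta^2\to0\;\;\mbox{as $\mu\to0$}. \]
Applying \eqref{eq5.5} to $\zeta\chi_\mu$ and letting $\mu\to0$ gives the extension.

Finally take $\zeta=\xi^{(p+2)/2}$, where $\xi\geq0$ equals $1$ in $B_R$, vanishes outside $B_{2R}$ and has $|\nabla\xi|\leq1/R$. By H\"older's inequality,
\[ \int_{M\cap B_R}\ell^{p+2}\leq C\int|\nabla\xi|^{p+2}\leq CR^{1-p}. \]
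Since $p>1$, letting $R\to\infty$ shows that $\ell\equiv0$.
\end{proof}

\section{Interior estimates for graphs}
\label{sec6}

In this section we prove Theorem~\ref{th3.1}. Suppose it is false. Then for each large $j$ it fails with $\delta=1/j$ and some constant $C_0=C_j$. So there is a solution for which
\[ 0<\mu_j:=\inf\Big\{\frac{r(X)}{1-|x|}:\ X=(x,u(x)),\ |x|<1\Big\}\leq\frac1{j(1+C_j)}. \]
Choose $X_j=(x_j,u(x_j))$ where the quotient is at most $2\mu_j$, and put $r_j=r(X_j)$. Then $r\geq r_j/4$ over the ball $|x-x_j|\leq(1-|x_j|)/2$, whose radius is at least $r_j/(4\mu_j)$.

Translate $X_j$ to the origin and dilate by $1/r_j$. We obtain functions $u_j$ on balls exhausting $\bfR^3$, with graphs $M_j$ and subgraphs $G_j$, such that
\be\label{eq6.1}
r(0)=1,\qquad r\geq\tfrac14\;\;\mbox{on $M_j$}.
\ee
Since $r_jC_j\to0$, the rescaled equations $F_j(\kappa)=\Psi_j$ satisfy
\be\label{eq6.2}
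|F_j(\kappa)-F_c(\kappa)|\leq o(1)(1+|\kappa|),\qquad\sup_{M_j}|\Psi_j|=o(1).
\ee
Along a subsequence the metrics converge in $C^1$, locally in $x$ and uniformly in $z$, to a constant product metric. We use this metric as the Euclidean structure of $\bfR^4$.

By \eqref{eq6.1} and Lemma~\ref{lem2.2} we may assume that $G_j$ converges locally in $C^1$, with multiplicity one, to a solution $G$ of $F_c=0$. Its boundary $M$ is properly embedded and contains $0$. Replacing $u_j$ by $-u_j$ interchanges the two sides of $M$ and changes the sign of $c$. As $F_c$ is concave for $c\geq0$, Lemma~\ref{lem2.3} shows that $M$ is a $C^{2,\alpha'}$ solution of \eqref{eq1.8}.

We shall show that $M$ is a single hyperplane. Then $r(0)>1$ on $M_j$ for large $j$, contradicting \eqref{eq6.1}. The hypersurface $M$ need not be a graph, but it retains the following property of graphs.

\begin{lemma}\label{lem6.1}
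Let $V\subset\bfR^4$ be compact. Suppose that near each point of $\partial V\setminus\intr G$, $V$ is a smooth region whose boundary has $F_c(\kappa)>0$ for the outer normal. Then $V\subset G$.
\end{lemma}

\begin{proof}
Write $\partial V=S\cup S'$ with $S,S'$ compact, where $S'\subset\intr G$, and near $S$ the boundary is smooth with $F_c>0$. If $V\not\subset G$, then for large $j$ we have $\tau_j=\max_V(z-u_j)>0$, while $z<u_j$ on $S'$. So the maximum is attained on $S$. Then $V-\tau_j$ lies in $G_j$ and touches $M_j$ at a point of $S-\tau_j$. Since $G_j^*$ is a supersolution, \eqref{eq6.2} gives $\min_SF_c\leq o(1)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem6.2}
Every component of $M$ is a hyperplane.
\end{lemma}

\begin{proof}
We may assume $c\geq0$. Let $D$ be a compact connected smooth domain in $M^+$; if $c=0$ we allow any such $D\subset M$. Let $\phi$ be the principal Dirichlet eigenfunction of $\mathcal L$ on $D$. Thus $\mathcal L\phi=\mu\phi$ with $\mu$ real, $\phi>0$ inside $D$, and $\nabla\phi\neq0$ on $\partial D$.

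Suppose $\mu>0$. Since $\mathcal L(\phi^2)>0$ near $\partial D$, for small $t>0$ the function $\varphi=\phi+t\phi^2-t^2$ satisfies
\[ \mathcal L\varphi>0\mbox{ on $D$},\qquad\varphi<0\mbox{ on $\partial D$},\qquad\max\varphi>0. \]
For $0<\tau\ll\tau_1\ll1$ let
\[ V=\{X+s\nu(X):\ X\in D,\ -\tau_1\leq s\leq\tau\varphi(X)\}. \]
The bottom and lateral faces of $V$ lie in $\intr G$. On the top face $F_c=\tau\mathcal L\varphi+O(\tau^2)>0$. But $V\not\subset G$, contrary to Lemma~\ref{lem6.1}. Hence $\mu\leq0$ and $M$ is stable.

If $c=0$ we apply the theorem of Chodosh and Li \cite{CL} that a complete, connected, two-sided stable minimal hypersurface in $\bfR^4$ is a hyperplane.

If $c>0$, it remains to check the volume growth required in Theorem~\ref{th5.1}. The principal curvatures in the $j$-th metric and the Euclidean ones differ by $o(1)(1+|\kappa|)$. So by \eqref{eq6.2}, over any fixed ball the Euclidean mean curvature of $M_j$ satisfies
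\[ H\geq(c-o(1))|\kappa|-o(1)\geq-o(1) \]
in the viscosity sense. The sup-convolutions of $u_j$ are semiconvex and satisfy $H\geq-o(1)$ almost everywhere, hence in the sense of distributions. So $u_j$ does too. In other words, the upward unit normal of $M_j$, extended independently of $z$, is a continuous unit vector field with divergence at most $o(1)$. Mollify it and apply the divergence theorem in $G_j\cap B_R$. This gives $|M_j\cap B_R|\leq|\partial B_R|+o(1)$, and therefore $|M\cap B_R|\leq|\partial B_R|=2\pi^2R^3$.
\end{proof}

\begin{lemma}\label{lem6.3}
$M$ is connected.
\end{lemma}

\begin{proof}
Otherwise two adjacent parallel components of $M$ bound a slab $\{0<t<d\}$, in Euclidean coordinates $(y,t)\in\bfR^3\times\bfR$. Replacing $u_j$ by $-u_j$ if necessary, we may assume that the slab lies outside $G$. Choose $\mu>0$ so that the hyperplanes $t=-\mu$ and $t=d+\mu$ lie in $\intr G$. Since $|c|<1$, we can choose $k>0$ with $F_c(-1,-1,k)>0$. Let
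\[ V=\{-\mu\leq t\leq d+\mu,\ |y|^2-kt^2\leq R^2\}. \]
On the lateral face of $V$ we have $R\kappa\to(-1,-1,k)$ uniformly as $R\to\infty$. For large $R$, Lemma~\ref{lem6.1} gives $V\subset G$. This is absurd, since $V$ meets the slab.
\end{proof}

This completes the proof of Theorem~\ref{th3.1}, and with it the proofs of Theorems~\ref{th1.2} and \ref{th1.5}.

\section{Nonexistence in higher dimensions}
\label{sec7}

To prove Theorem~\ref{th1.4} we construct a solution with a conical singularity, and barriers on both sides which force every solution to coincide with it. The model is the theory of minimizing cones \cite{BDG}. The explicit barrier below is similar to that of De Philippis and Paolini \cite{DP}.

We use the unit ball model, in which the hyperbolic and Euclidean principal curvatures are related by
\be\label{eq7.1}
\kappa=\frac{1-r^2}2\,\kappa^e-(X\cdot\nu)\mathbf 1,\qquad r=|X|,\quad\mathbf 1=(1,\dots,1).
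\ee
Write $X=(X',X'')\in\bfR^{n-1}\times\bfR^2$, with $|X'|=r\sin\theta$ and $|X''|=r\cos\theta$. In this section
\[ \alpha=n-2,\qquad\mu=\tan\theta_0=\frac1{100},\qquad\beta=\frac{\alpha}{\mu^2}. \]

\subsection{The curvature function}
Put $\xi=|X'|$, $\zeta=\mu|X''|$ and $b=\zeta^3-\xi^3$. The function $b$ is $C^2$, has the sign of $\theta_0-\theta$, and has no critical point except $0$. A direct calculation gives
\be\label{eq7.2}
\kappa^e[b]=\frac3{|Db|}(\xi,\dots,\xi,-\mu^2\zeta,k),\qquad
k=-\frac{2\mu^2\xi\zeta(\xi^3-\zeta^3)}{\xi^4+\mu^2\zeta^4},
\ee
where $\xi$ occurs $\alpha$ times. Consider the concave function
\[ f_0(\kappa)=\sum\kappa_i+(\beta-1)\min\kappa_i. \]
We have
\[ \tfrac13|Db|\,f_0(\kappa^e[b])=\min\{\alpha(\xi-\zeta)+k,\ \alpha\xi-\mu^2\zeta+\beta k\}. \]
Since $\xi^{4-j}\zeta^j\leq\mu^{-j/2}(\xi^4+\mu^2\zeta^4)$ for $j=1,2,3$, we get $|k|\leq6\sqrt\mu\,|\xi-\zeta|=0.6\,|\xi-\zeta|$. So the first entry of the minimum has the sign of $\xi-\zeta$, with a simple zero. Since $2t(1-t^3)<0.95$ on $[0,1]$, for $\xi\geq\zeta$ we have $\beta k\geq-0.95\,\alpha\xi$, and the second entry is positive. Therefore
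\be\label{eq7.3}
\mbox{$rf_0(\kappa^e[b])$ has the sign of $\theta-\theta_0$, with a simple zero at $\theta_0$.}
\ee
This expression depends only on $\theta$. At $\theta_0$ the vector $\kappa^e[b]$ is a positive multiple of $\kappa^*=(1,\dots,1,-\mu^2,0)$, near which $f_0$ is linear.

Let $\varrho$ be a radial mollifier on $\bfR^n$ with small support, and define
\[ f(\kappa)=c_0\int f_0\Big(\kappa+\eta\sum\kappa_i\Big)\varrho(\eta)\,d\eta, \]
with $c_0$ chosen so that $f(\mathbf 1)=1$. Then $f$ is symmetric, concave and homogeneous on $\bfR^n$, and smooth where $\sum\kappa_i>0$. If the support is small enough, the $f_i$ lie between positive constants, $f=c_0f_0$ near the ray through $\kappa^*$, and \eqref{eq7.3} holds for $f$. Since $f\leq c_0f_0$, the cone $K=\{f>0\}$ lies in $\{\sum\kappa_i>0\}$. So $f$ satisfies \eqref{eq1.3}--\eqref{eq1.4} in $K$.

\subsection{A singular solution}

\begin{lemma}\label{lem7.1}
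Given $\e>0$, for every sufficiently small $\sigma>0$ there is $\omega\in C^2(0,1)\cap C^0[0,1]$ with $\omega(0)=0$ and
\be\label{eq7.4}
|\omega|+r|\omega'|+r^2(1-r)|\omega''|\leq\e,
\ee
such that the hypersurface $\theta=\theta_0+\omega(r)$, with normal pointing towards smaller $\theta$, satisfies \eqref{eq1.1}.
\end{lemma}

\begin{proof}
Define $y$ by $r\theta'=y/\sqrt{1-y^2}$, and let $q=(1+r^2)/(1-r^2)$. By \eqref{eq7.1}, equation \eqref{eq1.1} reads
\be\label{eq7.5}
f(\Lambda-qy\mathbf 1)=\frac{2r\sigma}{1-r^2},
\ee
where
\[ \Lambda=\big(\sqrt{1-y^2}\cot\theta,\dots,\sqrt{1-y^2}\cot\theta,\,-\sqrt{1-y^2}\tan\theta,\,-ry'\big). \]
By uniform ellipticity this determines $y'$ as a locally Lipschitz function of $(r,\theta,y)$. Fix $r_1\in(\frac12,1)$.

On $(0,r_1]$ we first replace $f$ by its linear expression near $\kappa^*$. With $m=1+\alpha+\beta$ and $U=-\alpha\log\sin\theta-\beta\log\cos\theta$, the equation becomes
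\[ ry'=-\sqrt{1-y^2}\,U'(\theta)-mqy-\frac{2r\sigma}{c_0(1-r^2)}. \]
The function $U$ is uniformly convex with minimum at $\theta_0$. Put
\[ E=U(\theta)-U(\theta_0)-\tfrac12\log(1-y^2). \]
As long as $|y|\leq\frac12$,
\[ rE'=-\frac1{1-y^2}\Big(mqy^2+\frac{2r\sigma y}{c_0(1-r^2)}\Big)\leq C(r_1)\sigma^2r^2. \]
Solve with $(\theta,y)=(\theta_0,0)$ at $r=\rho$ and let $\rho\to0$. For small $\sigma$ we obtain a solution on $(0,r_1]$ with
\[ |\omega|+|y|+r|y'|\leq C(r_1)\sigma r. \]
Then $\Lambda-qy\mathbf 1$ is close to $\kappa^*/\mu$, so this is a solution of \eqref{eq7.5}.

We continue it to $r\geq r_1$ by \eqref{eq7.5}. While $|\omega|\leq\theta_0/2$, the first $n-1$ entries of $\Lambda$ are bounded. So uniform ellipticity gives
\[ \frac{ry'}q=-\gamma(r)y+O(\sigma+1-r),\qquad C^{-1}\leq\gamma(r)\leq C, \]
with constants independent of $r_1$. Hence $|y|$, $(1-r)|y'|$ and $|\omega|$ stay below $C(r_1)\sigma+C(1-r_1)$. Choosing first $r_1$ close to $1$ and then $\sigma$ small, we see that the solution exists up to $r=1$ and satisfies \eqref{eq7.4}.
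\end{proof}

\subsection{Proof of Theorem~\ref{th1.4}}
Fix a cutoff function $\chi$ on $[0,\pi/2]$, equal to $1$ near $\theta_0$ and to $0$ near the endpoints. Put
\[ \tilde b(r,\theta)=b\big(r,\theta-\chi(\theta)\omega(r)\big). \]
For small $\e$ this function is continuous on the closed ball, and it is $C^2$ without critical points in the punctured open ball. It has the sign of $\theta_0+\omega(r)-\theta$. We claim that, for small $\e$ and $\sigma$,
\be\label{eq7.6}
f(\kappa[\tilde b])>\sigma\;\mbox{ where $\tilde b<0$},\qquad
f(\kappa[\tilde b])<\sigma\;\mbox{ where $\tilde b>0$}.
\ee

Let $\mathcal K=2r\kappa[\tilde b]$ and $\mathcal K_0=2r\kappa[b]$, with entries ordered as in \eqref{eq7.2}. By \eqref{eq7.1},
\[ \mathcal K_0=(1-r^2)\,r\kappa^e[b]-\frac{6rb}{|Db|}\mathbf 1. \]
Here $r\kappa^e[b]$ depends only on $\theta$. The coefficient $-6rb/|Db|$ is $r^2$ times a function of $\theta$ which has the sign of $\theta-\theta_0$ and a simple zero. So by \eqref{eq7.3}, $f(\mathcal K_0)$ has the sign of $\theta-\theta_0$ on the closed rectangle $[0,1]\times[0,\pi/2]$.

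The vector $r\kappa^e[\tilde b]$ is a function of $\theta$, $\omega$, $r\omega'$ and $r^2\omega''$. It is affine in the last of these and smooth for $\theta$ in the support of $\chi$. By \eqref{eq7.4}, as $\e\to0$ we therefore have $\mathcal K\to\mathcal K_0$ uniformly, and $\partial_\theta\mathcal K\to\partial_\theta\mathcal K_0$ uniformly for $\theta$ near $\theta_0$.

There is $r_2<1$ such that all entries of $\partial_\theta\mathcal K_0(r,\theta_0)$ are positive for $r_2\leq r\leq1$. For $0\leq r\leq r_2$, $f$ is linear near $\mathcal K_0(r,\theta_0)$, and $\partial_\theta f(\mathcal K_0)>0$ at $\theta_0$. So on a fixed interval $I$ about $\theta_0$, $f(\mathcal K)$ is strictly increasing in $\theta$ for all $r$ and all small $\e$. It equals $2r\sigma$ at $\theta_0+\omega(r)$, which proves \eqref{eq7.6} for $\theta\in I$. Outside $I$, $|f(\mathcal K_0)|$ has a positive lower bound, and \eqref{eq7.6} follows for small $\e$ and $\sigma$.

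Now let
\[ \Omega=\bfS^n\cap\{\tilde b<0\}=\bfS^n\cap\{\theta>\theta_0+\omega(1)\}. \]
A stereographic projection from a point of $\Omega'$ turns $\Omega$ into a bounded domain with analytic boundary $\bfS^{n-2}\times\bfS^1$. Suppose that a $C^2$ solution $\Sigma=\partial G$ spans $\Omega$. Then $\tilde b\geq0$ on $\partial_\infty G^*$. If $\tilde b$ were negative somewhere on $G^*$, it would attain a negative minimum over $G^*$ at a point of $\Sigma$. There $f(\kappa[\tilde b])\leq f(\kappa[\Sigma])=\sigma$, contrary to \eqref{eq7.6}. So $\tilde b\geq0$ on $G^*$, and in the same way $\tilde b\leq0$ on $G$.

Hence $\Sigma=\{\tilde b=0\}$. But the tangent cone of this set at the origin is $\{\theta=\theta_0\}$, which is not a hyperplane. This contradiction completes the proof. \qed

\end{document}
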